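\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ee}{\mathbf e}
\newcommand{\on}{\mathrm{on}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}

\begin{document}

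\title[Centers in arbitrary type]{Parabolic category $\cO$ and the Springer fiber in arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the center of every block of parabolic category $\cO$ for every complex semisimple Lie algebra. Its dimension is the number of irreducible modules. The center of a regular block is the cohomology algebra of the corresponding Springer fiber, as it is for $\mathfrak{gl}_n$, if and only if the nilpotent element is special.
\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a complex semisimple Lie algebra with Cartan subalgebra $\h$, positive roots $\Phi^+$ and Weyl group $W$. A set $J$ of simple roots determines a parabolic subgroup $W_J$ with positive roots $\Phi_J^+$, and we put $\ell_J:=|\Phi_J^+|$. Fix $J$, together with a dominant element $\xi\in\h^*$ of the root lattice whose stabilizer is $W_J$. Let $\Omega:=W\xi$. The algebra $\C[\Omega]$ of functions on this finite set is a $W$-module. Let $V$ be the sum of those irreducible submodules of $\C[\Omega]$ whose $a$-invariant, in the sense of Lusztig \cite{L1}, is largest. (The trivial module has $a=0$.) Let $V_r$ be the span of the products $pv$, for $v\in V$ and polynomials $p$ on $\h^*$ of degree at most $r$. Then
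$$
F_r:=\{f\in\C[\Omega]\mid fV\subseteq V_r\}\qquad(r\geq0)
$$
is an algebra filtration of $\C[\Omega]$. We denote the associated graded algebra by $C^J$.

Let $K$ be a second set of simple roots and $\Omega_K$ the set of free $W_K$-orbits on $\Omega$. Define $\partial_K:\C[\Omega]\to\C[\Omega_K]$ by
$$
(\partial_Kf)(\omega):=\sum_{k\in W_K}\frac{f(k\omega)}{D_K(k\omega)},
\qquad D_K(\omega):=\prod_{\alpha\in\Phi_K^+}\langle\omega,\alpha^\vee\rangle .
$$
The subspaces $F^K_r:=\partial_KF_{r+\ell_K}$ form an algebra filtration of $\C[\Omega_K]$ (see Theorem~\ref{singular}). Let $C^J_K$ be the associated graded algebra, so that $C^J_\emptyset=C^J$. Here are some special cases.
\begin{itemize}
\item If $J=\emptyset$, then $V$ is spanned by the sign function and $F_r$ consists of the polynomial functions of degree at most $r$. So $C^J$ is the coinvariant algebra.
\item In type $A$ the same description of $F_r$ holds for all $J$, and $C^J$ is the cohomology algebra of a Springer fiber in the form given by Garsia and Procesi \cite{GP}. The algebras $C^J_K$ are the algebras $C^\mu_\nu$ of \cite{B2}; this follows from Theorem~\ref{springer} and \cite{BO}.
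\item If $\g$ is simple of rank two and $|J|=1$, then $V$ consists of the functions with sum zero. The algebra $C^J$ has Hilbert polynomial $1+(|\Omega|-1)q$.
\end{itemize}

We show that these algebras are centers of categories of $\g$-modules. Let $\mathfrak p$ be the standard parabolic subalgebra of type $J$, and let $\lambda$ be a dominant integral weight with stabilizer $W_K$. Write $\cO^J_K$ for the category of locally $\mathfrak p$-finite modules in category $\cO$ whose composition factors have highest weights in $W\lambda-\rho$. For $K=\emptyset$ we take $\lambda=\rho$ and write $\cO^J$. The center $Z(\cO^J_K)$ is the endomorphism algebra of the identity functor. On the geometric side, let $e$ be a regular nilpotent element in the Levi subalgebra of type $J$ of the Langlands dual algebra $\g^\vee$. The {\em Springer fiber} $\cB_e$ is the variety of Borel subalgebras of $\g^\vee$ containing $e$. The {\em Spaltenstein variety} $\cB_{e,K}$ consists of the parabolic subalgebras of type $K$ whose nilradical contains $e$.

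\vspace{2mm}\noindent{\bf Main Theorem.}
{\em Let $\g$, $J$ and $K$ be arbitrary.
\begin{itemize}
\item[(i)] $Z(\cO^J_K)\cong C^J_K$. In particular, the dimension of $Z(\cO^J_K)$ is the number of irreducible modules in $\cO^J_K$.
\item[(ii)] The algebras $Z(\cO^J)$ and $H^*(\cB_e,\C)$ are isomorphic if and only if $e$ is special. In that case $Z(\cO^J_K)\cong H^*(\cB_{e,K},\C)$ for every $K$.
\end{itemize}}
\vspace{2mm}

The isomorphism in (i) is obtained as follows. Deform highest weights by $t\xi$, for a formal variable $t$. The generalized Verma modules in $\cO^J_K$ are indexed by $\Omega_K$, so an element of the deformed center gives a $\C[[t]]$-valued function on $\Omega_K$. We prove that the functions which arise form the completed Rees algebra $\prod_rt^rF^K_r$, and that every element of $Z(\cO^J_K)$ lifts to the deformation. By Soergel's theorem \cite[Theorem 11]{So}, a block with non-integral weights is equivalent to an integral block for another semisimple Lie algebra. So (i) covers all blocks of parabolic category $\cO$.

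The case $J=\emptyset$ is due to Soergel \cite{So}. For $\mathfrak{gl}_n$, where every nilpotent element is special, the regular case of (ii) was conjectured by Khovanov \cite{Kh} and proved by Brundan \cite{B2} and Stroppel \cite{St}. Brundan also found the centers of the singular blocks, and Brundan and Ostrik \cite{BO} identified these with the cohomology of Spaltenstein varieties. Both proofs of the conjecture rely on the surjectivity of $Z(\g)\to Z(\cO^J_K)$, obtained in \cite{B1} from cyclotomic Hecke algebras. This fails in other types, already in rank two. Outside type $A$, Ehrig and Stroppel \cite{ES} treated the categories attached to isotropic Grassmannians by diagrammatic methods. We know of no earlier determination of even the dimension of the center in general.

The difficult point is the inequality $\dim Z(\cO^J)\leq|\Omega|$. We realize the center as the lowest compactly supported cohomology group of a variety $Y_J$; for $J=\emptyset$, Koppensteiner \cite{Ko} has given a description of this kind for the whole Hochschild cohomology. We then show that the equivariant cohomology of $Y_J$ does not jump when the constant sheaf is deformed to a generic local system. For this we compare a covering space of $Y_\emptyset$ with a moduli space of irregular connections, whose cohomology is visibly even. The comparison rests on Boalch's Stokes theory \cite{Bo}, and the spaces are versions of the simplest de Rham and Betti spaces of Bezrukavnikov, Boixeda Alvarez, McBreen and Yun \cite{BBMY}. Evenness identifies the equivariant cohomology with an explicit module $\cZ$ in two sets of variables, and a symmetry exchanging the two sets gives the required flatness. Modules like $\cZ$ arise from unramified affine Springer fibers \cite{GKM,BL}, and a relation to the Hecke category was anticipated by Boixeda Alvarez and Losev \cite{BL}.

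Section 2 introduces the varieties $Y_J$. We prove evenness in \S3 and flatness in \S4. Category $\cO$ enters in \S5, where the regular case of (i) is proved. In \S6 we pass to singular blocks by means of trace maps, an idea taken from \cite{B2}. Part (ii) is proved in \S7.

\section{Preliminaries}

Put $N:=|\Phi^+|$ and $n:=\dim\h$. Let $G$ be the simply connected group with Lie algebra $\g$. Let $B=TU$ and $B^-=TU^-$ be its positive and negative Borel subgroups, $P\supseteq B$ the parabolic subgroup of type $J$, and $X:=G/P$. Thus $\dim X=N-\ell_J$. The map $\ee:\h\to T$, $\eta\mapsto\exp(2\pi i\eta)$, has as kernel the coroot lattice $\Lambda=\pi_1(T)$. Define
\begin{gather*}
Y_J:=\{(u,v,x)\in U\times U^-\times X\mid ux=vx\},\\
m_J:Y_J\to P/[P,P],\qquad (u,v,gP)\mapsto g^{-1}v^{-1}ug\,[P,P].
\end{gather*}
The torus $T$ acts on $Y_J$ by conjugating $u,v$ and translating $x$, and $m_J$ is invariant. For $J=\emptyset$ we write $m:Y\to T$.

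A commutative $\C[\Lambda]$-algebra $\Bbbk$ defines a local system on $T$ with stalk $\Bbbk$ at $1$. Let $\cL_\Bbbk$ be its pull-back to $Y$. Put $R:=\C[\h^*]$ and let $\hat R$ be its completion at $0$. Put $\A:=\C[[t]]$ and $\F:=\C((t))$. We use the homomorphisms
$$
\C[\Lambda]\to\hat R\to\A,\qquad e^\gamma\mapsto\exp(\gamma)\mapsto\exp(t\langle\xi,\gamma\rangle).
$$
Since $\xi$ vanishes on the coroots of $J$, the local systems on $T$ defined by $\A$ and $\F$ descend to $P/[P,P]$. We denote their pull-backs to $Y_J$ by $\cL_\A$ and $\cL_\F$ as well.

Equivariant cohomology with compact supports is written $H^*_{T,c}$. It is a module over $H^*_T(\mathrm{pt})=R':=\C[\h]$, and is the abutment of a spectral sequence starting from $R'\otimes H^*_c$. Each $H^i_{T,c}(Y_J,\cL_\Bbbk)$ is finitely generated over $\Bbbk$, and extension of coefficients is given by the derived tensor product. Set $d_J:=2N+2\ell_J$.

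\begin{Lemma}\label{generic}
$H^*_c(Y_J,\cL_\F)$ is concentrated in degree $d_J$, where it has dimension $|\Omega|$.
\end{Lemma}

\begin{proof}
Partition $Y_J$ into the locally closed pieces on which $x$ lies in $UwP/P\cap U^-w'P/P$, for $w,w'\in W/W_J$. If $w=w'$ then $x=wP$, and the piece is $(U\cap wPw^{-1})\times(U^-\cap wPw^{-1})$. This is an affine space of dimension $N+\ell_J$. It remains to show that a piece $S$ with $w\neq w'$ contributes nothing.

Write $x=\nu wP=\nu'w'P$, with $\nu\in U$ and $\nu'\in U^-$ depending algebraically on $x$. The formula
$$
\tau\cdot(u,v,x):=(\tau u\nu\tau^{-1}\nu^{-1},\ \tau v\nu'\tau^{-1}\nu'^{-1},\ x)
$$
defines a new action of $T$ on $S$. It multiplies $m_J$ by the image of $w'^{-1}(\tau)\,w^{-1}(\tau)^{-1}$. So the pull-back of $\cL_\F$ under the action map is $\cL'\boxtimes\cL_\F$, where $\cL'$ has the nontrivial monodromy $\gamma\mapsto\exp(t\langle w'\xi-w\xi,\gamma\rangle)$. The automorphism $(\tau,y)\mapsto(\tau,\tau\cdot y)$ of $T\times S$ now gives
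$$
H^*_c(T,\F)\otimes H^*_c(S,\cL_\F)\cong H^*_c(T,\cL')\otimes H^*_c(S,\cL_\F)=0.\qedhere
$$
\end{proof}

\begin{Lemma}\label{summand}
$H^*_{T,c}(Y_J,\cL_\A)$ is a direct summand of $H^*_{T,c}(Y,\cL_\A)$.
\end{Lemma}

\begin{proof}
The projection $\pi$ from $\{(g,x)\in G\times G/B\mid gx=x\}$ to $\{(g,x)\in G\times X\mid gx=x\}$ is a proper surjection between smooth connected varieties of the same dimension. So the constant sheaf is a $G$-equivariant direct summand of $R\pi_*\C$. The map $Y\to Y_J$ is the base change of $\pi$ along $(u,v,x)\mapsto(v^{-1}u,x)$. Apply proper base change and the projection formula.
\end{proof}

\section{Irregular connections}

In this section we show that $H^*_c(Y,\cL_{\C[\Lambda]})$ is even. First we replace $Y$ by
$$
Y':=\{(g,x,\eta)\in G\times G/B\times\h\mid g\in U^-\ee(\eta)U,\ g\text{ unipotent},\ gx=x\}.
$$
This is a covering space of an open subset of the Springer resolution of the unipotent variety. So it is a complex manifold of dimension $2N$.

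\begin{Lemma}\label{transfer}
$H^i_c(Y,\cL_{\C[\Lambda]})\cong H^i_c(Y',\C)$ for all $i$.
\end{Lemma}

\begin{proof}
Let $\mathcal Y$ be the space of all $(b,v,gB,\eta,\eta')\in B\times U^-\times G/B\times\h\times\h$ such that $b\in\ee(\eta)U$ and $g^{-1}v^{-1}bg\in\ee(\eta')U$. The subspace $\eta=0$ is the covering $Y\times_T\h$, whose compactly supported cohomology is $H^*_c(Y,\cL_{\C[\Lambda]})$. The subspace $\eta'=0$ is identified with $Y'$ by means of $v^{-1}b$.

Stratify $\mathcal Y$ by the Schubert cell containing $gB$. On the stratum indexed by $w$, write $gB=\nu wB$ with $\nu\in U\cap wU^-w^{-1}$. Then $\zeta\in\h$ acts on the stratum by
$$
b\mapsto b\,\nu\ee(\zeta)\nu^{-1},\qquad\eta\mapsto\eta+\zeta,\qquad\eta'\mapsto\eta'+w^{-1}\zeta .
$$
So if $p:\mathcal Y\to\h$ is either of the maps $\eta,\eta'$, it restricts to a trivial fiber bundle on each stratum. Hence $Rp_!\C$ is a finite iterated extension of complexes with constant cohomology sheaves. As $\h$ is contractible, its own cohomology sheaves are constant. Thus $H^i_c(p^{-1}(0))\cong H^{i+2n}_c(\mathcal Y)$ for both choices of $p$.
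\end{proof}

Fix a regular element $h_0\in\h$. We need two results from \cite[\S2]{Bo}. They concern holomorphic connections on a $G$-bundle over a disc, framed at the origin, which have the form
\begin{equation}\label{pole}
\nabla=d-\big(h_0z^{-2}+O(z^{-1})\big)dz
\end{equation}
in a trivialization extending the framing, and have no other poles.
\begin{itemize}
\item[(B1)] There are a unique $\eta\in\h$ and a unique $\hat g\in G(\C[[z]])$ with $\hat g(0)=1$ such that $\hat g$ transforms $d-(h_0z^{-2}+\eta z^{-1})dz$ into $\nabla$. Their coefficients depend algebraically on those of $\nabla$.
\item[(B2)] On a fixed sector, $\nabla$ has a canonical horizontal section. Its monodromy is $S_-\ee(\eta)S_+$, with Stokes multipliers $S_-\in U^-$ and $S_+\in U$. The map $\nabla\mapsto(S_-,\eta,S_+)$ is a bijection from isomorphism classes of framed connections to $U^-\times\h\times U$. The section and the multipliers vary holomorphically in families.
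\end{itemize}
In general (B2) involves some pair of opposite Borel subgroups containing $T$. We have replaced $h_0$ by a $W$-conjugate so that this is our pair.

Let $\cM$ be the stack of quadruples $(\cE,s,\mathfrak b_\infty,\nabla)$ of the following kind. Here $\cE$ is a $G$-bundle on $\mathbb P^1$, $s$ is a framing at $0$, and $\mathfrak b_\infty$ is a Borel subalgebra of the fiber of $\ad\cE$ at $\infty$, with nilradical $\mathfrak n_\infty$. The connection $\nabla$ is regular on $\C^\times$, has the form (\ref{pole}) at $0$, and has at most a simple pole at $\infty$, with residue in $\mathfrak n_\infty$. The stack $\cM$ is affine and of finite type over the stack of triples $(\cE,s,\mathfrak b_\infty)$, so it is algebraic and locally of finite type.

\begin{Lemma}\label{smooth}
$\cM$ is a smooth separated algebraic space of dimension $2N$.
\end{Lemma}

\begin{proof}
By (B1), an isomorphism between two objects has Taylor series $\hat g_2\hat g_1^{-1}$ at $0$. So objects have no automorphisms, and $\cM$ is an algebraic space. Consider two families over a discrete valuation ring and an isomorphism over the generic point. Its Taylor series at $0$ has integral coefficients. A section of a vector bundle on the generic fiber of $\mathbb P^1$ with integral Taylor series is itself integral: otherwise, clearing denominators and reducing would give a nonzero section with zero Taylor series. Applying this in a faithful representation of $G$, we see that the isomorphism extends. So $\cM$ is separated.

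Deformations of an object are controlled by the complex $\nabla:\mathcal C^0\to\mathcal C^1$. Here $\mathcal C^0$ is the sheaf of sections of $\ad\cE$ which vanish at $0$ and take a value in $\mathfrak b_\infty$ at $\infty$. The sheaf $\mathcal C^1$ consists of the $\ad\cE$-valued one-forms with at most simple poles at $0$ and $\infty$ and residue at $\infty$ in $\mathfrak n_\infty$. The Killing form identifies this complex with its Serre dual. Its hypercohomology $\mathbb H^0$ vanishes because there are no infinitesimal automorphisms. Hence the obstruction space $\mathbb H^2$ vanishes too. Finally $\chi(\mathcal C^0)=\dim\g-\dim\g-N$, so $\dim\mathbb H^1=-2\chi(\mathcal C^0)=2N$.
\end{proof}

\begin{Lemma}\label{RH}
The complex manifold $\cM(\C)$ is isomorphic to $Y'$.
\end{Lemma}

\begin{proof}
Let $z':=1/z$. A logarithmic connection at $z'=0$ with nilpotent residue $y$ is isomorphic to $d+y\,dz'/z'$, by a unique isomorphism that is the identity on the fiber. This isomorphism depends holomorphically on parameters, since $\ad y$ has no nonzero eigenvalue. Fix a branch of $\log z'$ on the sector in (B2). We obtain an identification of $\cE_\infty$ with the set of horizontal sections on the sector, under which the monodromy is $\exp(\pm2\pi iy)$. So Borel subalgebras containing $y$ correspond to flags fixed by the monodromy. Conversely, a local system on a punctured disc with unipotent monodromy has a unique logarithmic extension with nilpotent residue.

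Use the canonical section of (B2) to identify the set of horizontal sections with $G$. Then $\mathfrak b_\infty$ gives a point $x\in G/B$, and we have a holomorphic map
$$
\cM(\C)\to Y',\qquad(\cE,s,\mathfrak b_\infty,\nabla)\mapsto(S_-\ee(\eta)S_+,\,x,\,\eta).
$$
Given a point of $Y'$, (B2) provides a unique framed connection on a disc about $0$. It extends uniquely to $\C$, and then uniquely over $\infty$ by the previous paragraph. The result is algebraic by GAGA. So the map is bijective. A holomorphic bijection between manifolds of the same dimension is an isomorphism.
\end{proof}

\begin{Theorem}\label{even}
$H^i_c(Y,\cL_{\C[\Lambda]})=0$ for odd $i$.
\end{Theorem}

\begin{proof}
By Lemmas~\ref{transfer} and \ref{RH}, it is enough to prove this for $H^i_c(\cM(\C),\C)$. Let $\mathrm{Bun}$ be the stack of $G$-bundles on $\mathbb P^1$ with a reduction to $U$ at $0$ and a reduction to $B$ at $\infty$. By the Birkhoff decomposition, its points are locally closed and are indexed by the affine Weyl group. Their automorphism groups are unipotent, and $\mathrm{Bun}$ is an increasing union of open substacks each having finitely many points.

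The group $U$ acts simply transitively on $h_0+\operatorname{Lie}U$. So to give a framing $s$ satisfying (\ref{pole}) is the same as to give a reduction to $U$ at $0$ for which the leading coefficient of $\nabla$ lies in $h_0+\operatorname{Lie}U$. Thus the preimage in $\cM$ of a point $\beta$ of $\mathrm{Bun}$ is $E_\beta/\operatorname{Aut}(\beta)$. Here $E_\beta$ is the set of connections on a fixed bundle satisfying affine-linear conditions at $0$ and $\infty$, so it is empty or an affine space. The action is free by Lemma~\ref{smooth}.

A nonempty preimage is therefore the base of a principal bundle with contractible total space and contractible structure group. So it is a contractible complex manifold. By Poincar\'e duality, its compactly supported cohomology lies in a single even degree. The theorem follows from the long exact sequences of the stratification, on passing to the direct limit over open subsets.
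\end{proof}

\section{The module $\cZ$}

Recall that $R$ is generated by the coroots and $R'$ by the roots. Let
$$
\cZ:=\Big\{(f_w)\in\bigoplus_{w\in W}R\otimes R'\ \Big|\ f_w-f_{s_\alpha w}\in(w^{-1}\alpha^\vee,\alpha)\text{ for all }w\in W,\ \alpha\in\Phi^+\Big\}.
$$
This is a bigraded $R\otimes R'$-module. Let $\cZ^\times$ be the $\C[\Lambda]\otimes R'$-module defined in the same way, with $\C[\Lambda]$ in place of $R$ and $e^{w^{-1}\alpha^\vee}-1$ in place of $w^{-1}\alpha^\vee$. Each is the kernel of a map of modules, and $\exp(\gamma)-1$ is a unit multiple of $\gamma$ in $\hat R$. So by flatness of $\hat R$,
\begin{equation}\label{complete}
\hat R\otimes_{\C[\Lambda]}\cZ^\times=\hat R\otimes_R\cZ .
\end{equation}

\begin{Lemma}\label{gkm}
The module $M:=H^*_{T,c}(Y,\cL_{\C[\Lambda]})$ is free over $R'$. It is isomorphic to $\cZ^\times$, with degree $j$ in $R'$ corresponding to cohomological degree $2N+2j$.
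\end{Lemma}

\begin{proof}
By Theorem~\ref{even} the spectral sequence degenerates, so $M$ is even and free over $R'$. We compute it by the method of Chang and Skjelbred \cite{CS}. Put $S:=\C[\Lambda]\otimes R'$. The $T$-fixed points of $Y$ are the points $(1,1,wB)$, and $m=1$ at each of them. By the localization theorem, restriction embeds $M$ in $\bigoplus_wS$, and becomes an isomorphism when all roots are inverted.

For $\alpha\in\Phi^+$, let a subscript $\alpha$ indicate that all other positive roots have been inverted. Freeness gives $M=\bigcap_\alpha M_\alpha$. Moreover $M_\alpha=H^*_{T,c}(Y^{T'},\cL)_\alpha$, where $T':=(\ker\alpha)^\circ$ and $\cL:=\cL_{\C[\Lambda]}$.

The variety $Y^{T'}$ has one component $\Sigma$ for each pair $\{w,s_\alpha w\}$, and each is a copy of the smooth surface $Y$ for $SL_2$. Take $w^{-1}\alpha>0$ and put $\gamma:=w^{-1}\alpha^\vee$. In coordinates, $u=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$, $v=\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$ and $x=[z:1]$. If $\kappa$ is the eigenvalue of $v^{-1}u$ on the line $x$, then $m=\gamma(\kappa)$, and the equations of $\Sigma$ are
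$$
z+b=\kappa z,\qquad\kappa(1+cz)=1 .
$$
The parts of $\Sigma$ over $z=\infty$ and $z=0$ are affine lines through the fixed points $w$ and $s_\alpha w$, of weights $\alpha$ and $-\alpha$. On them $m=1$. Each contributes a free $S$-module generated by its Thom class, which restricts to $\alpha$, respectively $-\alpha$, at the fixed point. The complement of the lines is $(\C^\times)^2$ with coordinates $(z,\kappa)$, and $T$ scales $z$ by $\alpha$. It contributes $S/(e^\gamma-1,\alpha)$, generated in degree $3$. As $M_\alpha$ is even, we get an exact sequence
$$
0\to H^*_{T,c}(\Sigma,\cL)_\alpha\to S_\alpha\oplus S_\alpha\to S_\alpha/(e^\gamma-1,\alpha)\to0 .
$$
On the compact curve $b=c=0$ we have $m=1$, and this curve meets each of the two lines transversally in its fixed point. So it has a class in $H^2_{T,c}(\Sigma,\cL)$, which maps to $(1,1)$. The surjection above is therefore a unit multiple of $(f,f')\mapsto f-f'$. Hence the image of $H^*_{T,c}(\Sigma,\cL)_\alpha$ at the two fixed points is
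$$
\{(\alpha f,-\alpha f')\mid f,f'\in S_\alpha,\ f-f'\in(e^\gamma-1,\alpha)\}.
$$
The other positive roots are not zero divisors on $S/(e^\gamma-1,\alpha)$. Intersecting over $\alpha$, we find that $M$ consists of the tuples $\big(\sgn(w)f_w\prod_{\alpha\in\Phi^+}\alpha\big)_{w}$ with $(f_w)\in\cZ^\times$.
\end{proof}

\begin{Lemma}\label{free}
$\cZ$ is free over $R'$, and also over $R$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{gkm} and (\ref{complete}), the completion $\hat R\otimes_R\operatorname{Tor}_1^{R'}(\cZ,\C)$ is zero. The $R$-module $\operatorname{Tor}_1^{R'}(\cZ,\C)$ is graded, and is finitely generated in each degree for the grading of $R'$. So it is zero, and the graded module $\cZ$ is free over $R'$.

Identify $R$ with $R'$ by a $W$-invariant form, and let $\sigma$ interchange the two tensor factors. For $(f_w)\in\cZ$ put $f'_w:=\sigma(f_{w^{-1}})$. With $\beta:=w^{-1}\alpha$ we have
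$$
f'_w-f'_{s_\alpha w}=\sigma(f_{w^{-1}}-f_{s_\beta w^{-1}})\in\sigma\big((w\beta^\vee,\beta)\big)=(w^{-1}\alpha^\vee,\alpha).
$$
So $f\mapsto f'$ is an involution of $\cZ$ exchanging the actions of $R$ and $R'$.
\end{proof}

\begin{Theorem}\label{count}
$\dim H^{d_J}_{T,c}(Y_J,\C)=|\Omega|$.
\end{Theorem}

\begin{proof}
By Lemmas~\ref{gkm} and \ref{free} and (\ref{complete}), every $H^i_{T,c}(Y,\cL_{\hat R})$ is a free $\hat R$-module. Hence every $H^i_{T,c}(Y,\cL_\A)$ is free over $\A$. By Lemma~\ref{summand}, so is every $H^i_{T,c}(Y_J,\cL_\A)$. Extending scalars to $\A/t\A$ and to $\F$ gives
$$
\dim H^i_{T,c}(Y_J,\C)=\dim_\F H^i_{T,c}(Y_J,\cL_\F).
$$
For $i=d_J$ the right hand side is $|\Omega|$, by Lemma~\ref{generic}.
\end{proof}

\section{Category $\cO$}

We can now compute the dimension of the center of a regular block.

\begin{Theorem}\label{dimension}
$\dim Z(\cO^J)=|\Omega|$.
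\end{Theorem}

\begin{proof}
By \cite[Theorem 3.5.1]{BGS}, $\cO^J$ is equivalent to the category of perverse sheaves on $X$ constructible along the $U$-orbits. Write this category as the module category of a finite dimensional algebra $A$. Let $\delta:X\to X\times X$ be the diagonal. Define $a:U\times X\to X\times X$ by $(u,x)\mapsto(ux,x)$, and put $\cK:=a_!\C[2N]$.

If $X_w$ is a Schubert cell of dimension $l$, the restriction of $\cK$ to $X_w\times X_w$ is $\C[2l]$. Its restriction to every other $U\times U$-orbit is zero. The orbits are affine, so $\cK$ is perverse. Any complex $\mathcal G$ constructible along the $U\times U$-orbits is equivariant for the contractible group $U\times U$. So adjunction gives
\begin{equation}\label{adj}
\Hom(\cK,\mathcal G[i])=H^i(X,\delta^!\mathcal G).
\end{equation}

By the K\"unneth formula, the perverse sheaves on $X\times X$ constructible along the orbits form the category of $A$-bimodules. Here $\mathcal F\boxtimes\mathbb D\mathcal F'$ corresponds to $\Hom_\C(F',F)$, where $\mathbb D$ is Verdier duality and $F,F'$ are the modules corresponding to $\mathcal F,\mathcal F'$. By (\ref{adj}) there is a natural isomorphism
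$$
\Hom(\cK,\mathcal F\boxtimes\mathbb D\mathcal F')\cong\Hom(\mathcal F',\mathcal F).
$$
The regular bimodule has the same property, and every injective bimodule is a sum of bimodules of this form. So $\cK$ corresponds to the regular bimodule, and $\End(\cK)\cong Z(\cO^J)$.

Now define $b:U^-\times X\to X\times X$ by $(v,x)\mapsto(vx,x)$, and let $p:U^-\times X\to U^-$ be the projection. By (\ref{adj}) and base change, $\Hom(\cK,\cK[i])$ is the $i$th cohomology of the costalk of $p_*b^!\cK$ at $1$. This complex is $T$-equivariant, and a cocharacter of $T$ contracts $U^-$ to $1$. By the contraction lemma \cite{Spr}, the costalk is $R\Gamma_c(U^-,p_*b^!\cK)$. The $U$-orbits and $U^-$-orbits on $X$ are transversal, so $b$ is transversal to the $U\times U$-orbits. Hence $b^!\cK=b^*\cK[2\ell_J]$. Since $p$ is proper and $Y_J$ is the fiber product of $a$ and $b$, we obtain
$$
\Hom(\cK,\cK[i])\cong H^{i+2\ell_J}_c(U^-\times X,b^*\cK)\cong H^{i+d_J}_c(Y_J,\C).
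$$
The left hand side vanishes for $i<0$. So the spectral sequence shows that $H^{d_J}_c(Y_J,\C)\cong H^{d_J}_{T,c}(Y_J,\C)$. Apply Theorem~\ref{count}.
\end{proof}

To find the multiplication we deform the category. For the moment let $K$ be arbitrary. The generalized Verma modules in $\cO^J_K$ have highest weights $w^{-1}\lambda-\rho$, where $w^{-1}\lambda$ is positive on the coroots of $J$. Sending such a module to the $W_K$-orbit of $\omega:=w\xi$ gives a bijection with $\Omega_K$, and we denote the module by $\Delta(\omega)$. Let $\Delta_\A(\omega)$ be its deformation over $\A$ with highest weight $w^{-1}\lambda-\rho+t\xi$. Identify $Z(\g)$ with $R^W$ by the Harish-Chandra isomorphism. Then $Z(\g)$ acts on $\Delta_\A(\omega)$ by evaluation at $\lambda+t\omega$, and these central characters are distinct.

We use the following standard facts about the deformed category over $\A$; see \cite{So} and \cite[\S2]{St}. Its projective objects are preserved by tensoring with finite dimensional modules, and have flags with sections $\Delta_\A(\omega)$. Reduction $Q\mapsto\bar Q$ modulo $t$ is a bijection on isomorphism classes of projectives. Homomorphisms between projectives form free $\A$-modules of finite rank, and their formation commutes with reduction and with extension to $\F$. Over $\F$ the category is semisimple, with the $\Delta_\F(\omega)$ as its irreducible objects, each having endomorphism algebra $\F$.

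Let $Z_K$ be the center of the category of deformed projectives lifting those of $\cO^J_K$. Taking eigenvalues on the $\Delta_\F(\omega)$ identifies $Z_K$ with a subalgebra of $\A[\Omega_K]$ of full rank. An element whose reduction is zero is $t$ times a central element. So reduction is an injection
\begin{equation}\label{reduce}
Z_K/tZ_K\hookrightarrow Z(\cO^J_K).
\end{equation}
By Theorem~\ref{dimension}, it is an isomorphism when $K=\emptyset$. We assume that $K=\emptyset$ for the rest of the section.

Let $\hat Z$ be the completion of $Z(\g)$ at the trivial central character, with maximal ideal $\mathfrak m$. Using coordinates centered at $\rho$, we have $\hat Z=\hat R$, and $p\in\hat Z$ acts on $\Delta_\A(\omega)$ by $p(t\omega)$. Let $Q$ be the deformation of the sum of the indecomposable projective-injective modules in $\cO^J$. Put $\Gamma:=\End(Q)$ and $\bar\Gamma:=\Gamma/t\Gamma=\End(\bar Q)$. We quote three results. In them, $\Delta:=\Delta(\xi)$ is the projective generalized Verma module and $M_0$ is the Verma module of highest weight $0$.
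\begin{itemize}
\item[(P1)] (Bernstein and Gelfand \cite[\S3]{BG}.) The projective functors on modules with generalized trivial central character are closed under composition and adjoints. The indecomposable ones are $\theta_w$ for $w\in W$, and $\theta_w$ is adjoint to $\theta_{w^{-1}}$. Put $\Theta:=\bigoplus_w\theta_w$. Then $\End(\Theta)$ is finitely generated over $\hat Z$, acting on the argument of the functor. The module $\Theta M_0$ is a projective generator of the principal block of $\cO$, and $\End(\Theta)/\mathfrak m\End(\Theta)=\End(\Theta M_0)$.
\item[(P2)] (Irving \cite{I}.) The module $\theta_w\Delta$ is zero unless $w$ has minimal length in $W_Jw$. For such $w$, these are the indecomposable projectives in $\cO^J$. Let $\mathbf c$ be the two-sided cell of the longest such $w$. Then all of these $w$ satisfy $w\leq_{LR}\mathbf c$, and $\theta_w\Delta$ is injective exactly when $w\in\mathbf c$. (We order cells so that $\{1\}$ is smallest.)
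\item[(P3)] (Mazorchuk and Stroppel \cite[\S2.3, Theorems 4.6 and 5.2]{MS}.) The algebra $\bar\Gamma$ is symmetric, and restriction is an isomorphism $Z(\cO^J)\to Z(\bar\Gamma)$.
\end{itemize}
For $\omega\in\Omega$, put $\epsilon(\omega):=\sgn(w)$, where $w$ is the shortest element with $w\xi=\omega$.

\begin{Lemma}\label{cell}
The multiplicity functions $\omega\mapsto(Q':\Delta(\omega))$ of the indecomposable projective-injective modules $Q'$ form a basis of $\epsilon V$.
\end{Lemma}

\begin{proof}
Identify the complexified Grothendieck group of $\cO^J$ with $\C[\Omega]$, sending $[\Delta(\omega)]$ to $\epsilon(\omega)$ times the characteristic function of $\omega$. For a simple reflection $s$, the class $[\theta_s\Delta(\omega)]$ is $[\Delta(\omega)]+[\Delta(s\omega)]$ if $s\omega\neq\omega$, and is zero otherwise. So $\theta_s$ acts as $1-s$. By the Kazhdan-Lusztig conjecture (a theorem), $\theta_w$ acts up to sign as the Kazhdan-Lusztig element $C_{w^{-1}}$ at $q=1$.

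By (P2), the projective-injective modules therefore span a submodule which is a cell module belonging to $\mathbf c$. The quotient is filtered by cell modules belonging to strictly smaller two-sided cells. The constituents of a cell module have the $a$-value of the cell, and $a$ is strictly increasing on two-sided cells \cite{L1,L3}. So the submodule is $V$.
\end{proof}

Every endomorphism $f$ of a projective-injective module has a class $[f]$ in the cocenter $\bar\Gamma/[\bar\Gamma,\bar\Gamma]$.

\begin{Lemma}\label{generate}
The cocenter of $\bar\Gamma$ is generated as a $\hat Z$-module by the classes of identity maps.
\end{Lemma}

\begin{proof}
Let $I$ be the submodule that these classes generate. The algebra $\End(\Theta M_0)$ has finite global dimension, so its radical lies in the span of commutators by Lenzing's theorem \cite{Le}. By (P1) and Nakayama's lemma, every endomorphism $\phi$ of $\Theta$ is congruent modulo commutators to a sum $\sum_yp_y\id_{\theta_y}$ with $p_y\in\hat Z$. Passing to adjoints is an anti-automorphism of $\End(\Theta)$. It permutes the $\id_{\theta_y}$, and exchanges the actions of $\hat Z$ on the argument and on the value of the functor. So we may assume that the $p_y$ act on the value. Evaluating on a projective-injective module $Q'$, we deduce that
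\begin{equation}\label{inI}
[\phi_{Q'}]=\sum_yp_y[\id_{\theta_yQ'}]\in I .
\end{equation}

Let $w\in\mathbf c$. All summands of $\theta_w\theta_y$ are indexed by elements $\geq_{LR}\mathbf c$. So by (P2), $\theta_w$ sends projectives to projective-injectives. Applying $\theta_w$ to a finite projective resolution, which then splits, we see that $\theta_wM$ is projective-injective for every $M\in\cO^J$; compare \cite{KMMZ}. The same holds for $\theta_{w^{-1}}$. By adjunction, $\theta_wL=0$ for each irreducible $L$ whose projective cover is not injective.

The cocenter is spanned by classes of endomorphisms $f$ of the modules $\theta_w\Delta$ for $w\in\mathbf c$. Such an $f$ lifts to the projective module $\theta_wM_0$. So by (P1) it equals $\phi_\Delta$ for some $\phi\in\End(\theta_w)$. The functor $\theta_w$ splits short exact sequences, so $M\mapsto[\phi_M]$ defines a linear map on the complexified Grothendieck group. It vanishes on the irreducibles $L$ just mentioned, and sends projective-injectives into $I$ by (\ref{inI}). These two families span the Grothendieck group. Indeed, the Cartan matrix is positive definite by BGG reciprocity, so its principal submatrix indexed by the projective-injectives is invertible. Hence $[f]=[\phi_\Delta]\in I$.
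\end{proof}

\begin{Theorem}\label{regular}
We have $Z_\emptyset=\prod_{r\geq0}t^rF_r$, and hence $Z(\cO^J)\cong C^J$. The socle of this algebra has dimension $\dim V$.
\end{Theorem}

\begin{proof}
By (P3), $Z_\emptyset/tZ_\emptyset=Z(\bar\Gamma)$, and the cocenter of $\bar\Gamma$ is dual to $Z(\bar\Gamma)$ as a module. So the cocenter is a faithful $Z_\emptyset/tZ_\emptyset$-module of dimension $|\Omega|$. Also $Z_\emptyset$ acts faithfully on $Q$. Hence every $\Delta_\F(\omega)$ occurs in $Q\otimes_\A\F$, and $\Gamma\otimes_\A\F$ is a product of $|\Omega|$ matrix algebras.

It follows that $\Gamma/[\Gamma,\Gamma]$ has dimension $|\Omega|$ both modulo $t$ and over $\F$. So it is free, and the $|\Omega|$ matrix traces identify it with a $Z_\emptyset$-stable lattice $\mathcal T\subset\F[\Omega]$. The class of the identity map of a summand of $Q$ goes to its multiplicity function. By Lemmas~\ref{cell} and \ref{generate} and Nakayama's lemma, $\mathcal T$ is the $\A$-span of the functions $p(t\omega)\epsilon(\omega)v(\omega)$, for $p\in\hat R$ and $v\in V$. That is,
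$$
\mathcal T=\epsilon\prod_{r\geq0}t^rV_r .
$$

We claim that $Z_\emptyset=\{z\in\F[\Omega]\mid z\mathcal T\subseteq\mathcal T\}$. If $z$ preserves $\mathcal T$ and is not in $Z_\emptyset$, choose $j\geq1$ minimal with $t^jz\in Z_\emptyset$. Then $t^jz$ is nonzero in $Z_\emptyset/tZ_\emptyset$ but acts as zero on $\mathcal T/t\mathcal T$, contradicting faithfulness. This proves the claim. Now $z=\sum_rt^rz_r$ preserves $\mathcal T$ if and only if $z_rV\subseteq V_r$ for all $r$, where $V_r=0$ for $r<0$. The functions in $V$ have no common zero, so this means that $z\in\prod_{r\geq0}t^rF_r$.

Finally, the socle of $Z(\bar\Gamma)$ is dual to the quotient of the cocenter by the action of the radical of $Z(\bar\Gamma)$. By Lemma~\ref{generate}, this quotient is spanned by the classes of the identity maps of the indecomposable summands of $\bar Q$. These classes are linearly independent even in the cocenter of $\bar\Gamma/\operatorname{rad}\bar\Gamma$. By Lemma~\ref{cell} there are $\dim V$ of them.
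\end{proof}

\section{Trace maps}

Now let $K$ be arbitrary, and let $E$ be the finite dimensional irreducible module with extremal weight $\rho-\lambda$. Tensoring with $E$ and with $E^*$, followed by projection, gives the translation functors $\theta^\out:\cO^J_K\to\cO^J$ and $\theta^\on:\cO^J\to\cO^J_K$. We have $\theta^\on\theta^\out\cong\mathrm{Id}^{\oplus|W_K|}$ by \cite{BG}. Extend central elements by zero to the other blocks, and define
\begin{align*}
\tau^\on&:Z(\cO^J)\to Z(\cO^J_K),&\tau^\on(z)_M&:=\tr_E(z_{E\otimes M}),\\
\tau^\out&:Z(\cO^J_K)\to Z(\cO^J),&\tau^\out(z)_M&:=\tr_{E^*}(z_{E^*\otimes M}),
\end{align*}
where $\tr_E$ is the partial trace over $E$. The same formulas define $\A$-linear maps between $Z_\emptyset$ and $Z_K$, compatible with (\ref{reduce}).

Put $D(\mu):=\prod_{\alpha\in\Phi^+}\langle\mu,\alpha^\vee\rangle$. Bernstein's formula \cite{Be} states that, for $p\in Z(\g)=R^W$, the partial trace of the action of $p$ on $E\otimes M$ is the action on $M$ of the central element
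\begin{equation}\label{bernstein}
\mu\mapsto\sum_\nu\dim E_\nu\ p(\mu+\nu)\,\frac{D(\mu+\nu)}{D(\mu)} .
\end{equation}

\begin{Lemma}\label{formulas}
Let $z\in Z_\emptyset$ and $z'\in Z_K$. If the $W_K$-orbit of $\omega$ is free, then
\begin{align*}
\tau^\on(z)(\omega)&=\sum_{k\in W_K}\sgn(k)\,z(k\omega)\frac{D(\rho+tk\omega)}{D(\lambda+t\omega)},\\
\tau^\out(z')(\omega)&=z'(\omega)\frac{D(\lambda+t\omega)}{D(\rho+t\omega)} .
\end{align*}
\end{Lemma}

\begin{proof}
We have $|w\rho-\lambda|\geq|\rho-\lambda|$, with equality only for $w\in W_K$. So the weights $\nu$ of $E$ with $\lambda+\nu\in W\rho$ are the extremal weights $k^{-1}\rho-\lambda$ for $k\in W_K$. For such a weight, $\lambda+t\omega+\nu=k^{-1}(\rho+tk\omega)$.

Choose $p\in Z(\g)\otimes\F$ with value $z(k\omega)$ at each of these points, and with value $0$ at $\lambda+t\omega+\nu$ for all other weights $\nu$ of $E$. This is possible since points at which different values are prescribed are not $W$-conjugate. Then $p$ and $z$ act in the same way on the semisimple module $E\otimes\Delta_\F(\omega)$. The first formula follows from (\ref{bernstein}) with $\mu=\lambda+t\omega$.

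The second is proved in the same way, using that $\lambda-\rho$ is the only weight $\nu$ of $E^*$ with $\rho+\nu\in W\lambda$.
\end{proof}

\begin{Lemma}\label{split}
The composite $\tau^\on\tau^\out$ is multiplication by $|W_K|$, both on $Z_K$ and on $Z(\cO^J_K)$.
\end{Lemma}

\begin{proof}
For $Z_K$ this follows from Lemma~\ref{formulas}, since $D(\lambda+tk\omega)=\sgn(k)D(\lambda+t\omega)$. In particular $\tau^\on\tau^\out(1)=|W_K|$, and this equation holds in $Z(\cO^J_K)$ too.

Let $z\in Z(\cO^J_K)$ and $M\in\cO^J_K$. As $\theta^\on\theta^\out$ is a sum of copies of the identity functor, $z$ acts on $\theta^\on\theta^\out M$ as $\theta^\on\theta^\out(z_M)$. Partial traces are natural in $M$, so $z_M$ can be pulled out of both of them. This gives $\tau^\on\tau^\out(z)=\tau^\on\tau^\out(1)\,z$.
\end{proof}

\begin{Theorem}\label{singular}
The map (\ref{reduce}) is an isomorphism, and $Z_K=\prod_{r\geq0}t^rF^K_r$. Hence $F^K$ is an algebra filtration and $Z(\cO^J_K)\cong C^J_K$.
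\end{Theorem}

\begin{proof}
By Lemma~\ref{split}, both versions of $\tau^\on$ are surjective. Since $Z_\emptyset\to Z(\cO^J)$ is surjective, so is $Z_K\to Z(\cO^J_K)$.

The function $d(\omega):=D(\rho+t\omega)$ is the image of a unit of $\hat Z$, so it is a unit of $Z_\emptyset$. Write $D(\lambda+t\omega)=t^{\ell_K}D_K(\omega)c(\omega)$. Here $c$ is the image of a unit of $\hat R^{W_K}$, which is the completion of $Z(\g)$ at $\lambda$. So $c$ is a unit of $Z_K$. Lemma~\ref{formulas} reads $\tau^\on(z)=c^{-1}t^{-\ell_K}\partial_K(dz)$. By Theorem~\ref{regular},
$$
Z_K=t^{-\ell_K}\partial_KZ_\emptyset=\prod_rt^r\partial_KF_{r+\ell_K}.
$$
The terms with $r<0$ vanish because $Z_K\subseteq\A[\Omega_K]$, and $Z_K$ is closed under multiplication.
\end{proof}

This proves part (i) of the Main Theorem. The category $\cO^J_K$ may be decomposable. Since idempotents lift to $Z_K$, the center of each indecomposable summand also has dimension equal to the number of its irreducible modules.

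\section{Springer fibers}

Let $d:=\dim\cB_e$, and let $\cB$ be the flag variety of $\g^\vee$. Cohomology has complex coefficients, and the Springer action is normalized so that $H^0(\cB_e)$ is trivial. For an irreducible $W$-module $\sigma$, let $O_\sigma$ be the nilpotent orbit attached to it by the Springer correspondence. We quote the following results.
\begin{itemize}
\item[(S1)] The cohomology of $\cB_e$ is even \cite{DLP}. The homology $H_*(\cB_e)$ is generated by $H_{2d}(\cB_e)$ as a module over $H^*(\cB)$ (Kato \cite[Theorem 3.5]{Ka}).
\item[(S2)] If $\sigma$ occurs in $H^i(\cB_e)$, then $e\in\overline{O_\sigma}$, and $e\in O_\sigma$ if and only if $i=2d$. If $e\in\overline O$, then the module attached to the trivial local system on $O$ occurs in $H^*(\cB_e)$ \cite{BM}.
\item[(S3)] Each orbit $O$ lies in the closure of a unique smallest special orbit $O^s$ \cite{Sp}. We have $a(\sigma)=\dim\cB_{e'}$ for $e'\in O_\sigma^s$; see \cite{L2} and \cite[\S2]{GM}.
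\end{itemize}

View $\xi$ as a cocharacter of the dual group. It centralizes $e$, so $\C^\times$ acts on $\cB_e$. The components of $\cB^{\C^\times}$ are indexed by $\Omega$. Each is a flag variety of the Levi subalgebra in which $e$ is regular, so it meets $\cB_e$ in one point. By (S1) and the localization theorem,
$$
\mathcal H:=H^*_{\C^\times}(\cB_e)\subseteq\C[\Omega][t]
$$
is a graded subalgebra of full rank, with $\mathcal H/t\mathcal H=H^*(\cB_e)$.

The image in $\mathcal H$ of $H^*_{\C^\times}(\cB)$ is spanned over $\C[t]$ by the functions $p(t\omega)$ for $p\in R$. The restriction map is $W$-equivariant, and becomes surjective when $t$ is inverted. So the Springer action on $\mathcal H$ is by permutation of $\Omega$. In particular $H^*(\cB_e)\cong\C[\Omega]$ as a $W$-module.

\begin{Lemma}\label{top}
Every constituent of $H^{2d}(\cB_e)$ is a constituent of $V$. We have $\dim H^{2d}(\cB_e)=\dim V$ if and only if $e$ is special.
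\end{Lemma}

\begin{proof}
Let $O$ be the orbit of $e$, and put $a_0:=\dim\cB_{e'}$ for $e'\in O^s$. If $\sigma$ occurs in $H^*(\cB_e)$, then $O^s$ lies in the closure of $O^s_\sigma$ by (S2). So by (S3), $a(\sigma)\leq a_0$, with equality if and only if $O_\sigma^s=O^s$. Equality holds for the constituents of $H^{2d}(\cB_e)$, which gives the first statement.

If $O=O^s$, then equality forces $O_\sigma=O$, so $\sigma$ occurs only in degree $2d$. If $O\neq O^s$, then the module attached to the trivial local system on $O^s$ has $a$-invariant $a_0$, and occurs in a degree less than $2d$.
\end{proof}

\begin{Theorem}\label{springer}
If $e$ is special, then $H^*(\cB_{e,K})\cong C^J_K$ as graded algebras for every $K$, with $F^K_r/F^K_{r-1}$ in degree $2r$. If $e$ is not special, then $H^*(\cB_e)$ and $C^J$ are not isomorphic as algebras.
\end{Theorem}

\begin{proof}
By (S1), the socle of the algebra $H^*(\cB_e)$ is $H^{2d}(\cB_e)$. So the second statement follows from Lemma~\ref{top} and the last part of Theorem~\ref{regular}.

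Suppose that $e$ is special. Let $\mathcal H^\vee\subset\C[\Omega][t,t^{-1}]$ be the dual lattice of $\mathcal H$ for the pairing $\sum_\omega f(\omega)f'(\omega)$. Then $\mathcal H^\vee/t\mathcal H^\vee=H_*(\cB_e)$. The lowest graded component of $\mathcal H^\vee$ is $t^{-d}V'$, for a submodule $V'\cong H_{2d}(\cB_e)$ of $\C[\Omega]$. Since $V$ is a sum of isotypic components, $V'=V$ by Lemma~\ref{top}. By (S1) and Nakayama's lemma,
$$
\mathcal H^\vee=t^{-d}\bigoplus_{r\geq0}t^rV_r .
$$
An element of $\C[\Omega][t,t^{-1}]$ preserves $\mathcal H^\vee$ if and only if it preserves $\mathcal H$. As $\mathcal H$ is a unital algebra, this means that it lies in $\mathcal H$. Therefore $\mathcal H=\bigoplus_rt^rF_r$.

The preimage of $\cB_{e,K}$ in $\cB$ lies in $\cB_e$. It is a bundle whose fibers are flag varieties of dimension $\ell_K$. Restriction to it, followed by integration along the fibers, gives a map
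$$
H^*_{\C^\times}(\cB_e)\to H^{*-2\ell_K}_{\C^\times}(\cB_{e,K}),
$$
and similarly in ordinary cohomology. These maps are split surjective, as in \cite{BM}. Indeed, they are induced fiber by fiber from the projection of the Springer sheaf of the Levi subalgebra of type $K$ onto its direct summand supported at zero. In particular, $\cB_{e,K}$ has even cohomology.

A fixed point of $\cB_{e,K}$ meets the Levi subalgebra of type $J$ in a parabolic subalgebra with a regular nilpotent element in its nilradical, hence in a Borel subalgebra. So the fixed points of $\cB_{e,K}$ are indexed by $\Omega_K$. By the localization formula, the displayed map is $\pm t^{-\ell_K}\partial_K$. Hence $H^*_{\C^\times}(\cB_{e,K})=\bigoplus_rt^rF^K_r$. Now reduce modulo $t$.
\end{proof}

Together with Theorem~\ref{singular}, this gives part (ii) of the Main Theorem.

\begin{Example}
Let $\g$ be of type $B_3$ and $J$ of type $A_2$. After rescaling, $\Omega=\{\pm1\}^3$. Then $\C[\Omega]=H_0\oplus H_1\oplus H_2\oplus H_3$, where $H_j$ is spanned by the square-free monomials of degree $j$. These modules are irreducible, with $a$-invariants $0,1,2,1$. So $V=H_2$ and $V_1=H_1\oplus H_2\oplus H_3$. We get
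$$
F_0=H_0,\qquad F_1=H_0\oplus H_1\oplus H_3,\qquad F_2=\C[\Omega].
$$
The center has Hilbert polynomial $1+4q+3q^2$, and is the cohomology algebra of the Springer fiber of Jordan type $(3,3)$ in $\mathfrak{sp}_6$. The cubic monomial contributes a class of degree one which does not come from $Z(\g)$.

In type $G_2$ with $|J|=1$, the Hilbert polynomial is $1+5q$ for both choices of $J$. Neither nilpotent element is special, and their Springer fibers have dimensions $2$ and $3$.
\end{Example}

\end{document}
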